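\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sM}{\mathsf M}
\newcommand{\sE}{\mathsf E}
\newcommand{\sJ}{\mathsf J}
\newcommand{\ea}{\mathsf a}
\newcommand{\eb}{\mathsf b}
\newcommand{\eu}{\mathsf u}
\newcommand{\jap}[1]{\langle #1\rangle}

\begin{document}

\title[Isothermal spheres and the gravothermal catastrophe]
{Stability of isothermal spheres and the gravothermal catastrophe
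for the Vlasov--Poisson--Boltzmann system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A self-gravitating gas of hard spheres in a ball with a specularly
reflecting wall is considered. An isothermal sphere is shown to be
nonlinearly stable if and only if its density contrast is smaller than
Antonov's value, which is approximately $709$. Below this value every
solution that starts nearby is global and converges exponentially fast to
an equilibrium. No symmetry is assumed, and the Knudsen number is
arbitrary. It is also proved that a non-rotating gas whose energy lies
below the Antonov energy either develops a singularity in finite time or
attains arbitrarily large densities.
\end{abstract}
\maketitle

\section{Introduction}
A gas in an insulated vessel is expected to settle down at the state of
largest entropy. If the gas moves under its own gravity, there is no such
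state. The entropy has at best a local maximum, and the gas may form an
ever denser and hotter core instead of coming to rest.
\smallskip

a) This was discovered by Antonov \cite{An62}. The critical points of the
entropy at fixed mass $\sM$ and energy $\sE$ in a ball of radius $R$ are
the {\sl isothermal spheres}. They are local maxima only as long as the
density at the center is less than about $709$ times the density at the
wall, and they do not exist if $\sE$ is less than about
$-0.335\,G\sM^2/R$. Lynden-Bell and Wood \cite{LW68} traced this to the
negative heat capacity of the core and named the resulting runaway the
{\sl gravothermal catastrophe}. See also Katz \cite{Ka78} and Padmanabhan
\cite{Pa89}.

These are statements about a functional. Whether the same threshold
governs the motion of the gas has been studied by formal linear analysis
and by numerical simulation, for fluid models in \cite{HS78,SB13}, for
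Fokker--Planck models in \cite{Co80,IK80}, and for a drift-diffusion
model in \cite{CRS02}. To our knowledge, there is no proof for a nonlinear
collisional kinetic equation, on either side of the threshold. We give one
for the Boltzmann equation.
\smallskip

b) Let $\Omega$ be the unit ball of $\R^3$, let $\cO=\Omega\times\R^3$,
and choose units with $G=1$. For a function $F$ on $\cO$ set
\[
\rho_F=\int F\,dv,\qquad j_F=\int vF\,dv,\qquad
U_F(x)=\int_\Omega\frac{\rho_F(y)}{|x-y|}\,dy .
\]
We extend $\rho_F$ and $j_F$ by zero, so that $-\Delta U_F=4\pi\rho_F$ in
$\R^3$. The problem is to find $F(t,x,v)\ge0$ with
\begin{equation}\label{VPB}
\left\{\begin{aligned}
\partial_tF+v\cdot\nabla_xF+\nabla U_F\cdot\nabla_vF&=Q(F,F)
 &&\text{in }\cO,\\
F(t,x,v)&=F(t,x,v-2(v\cdot x)x)&&\text{for }|x|=1,\\
F(0)&=F_0 .
\end{aligned}\right.
\end{equation}
Here $Q(F,G)=Q^+(F,G)-\nu(F)G$ is the hard-sphere collision operator,
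\[
Q^+(F,G)=\kappa\iint|v-v_1|F(v_1')G(v')\,d\sigma\,dv_1,\qquad
\nu(F)=4\pi\kappa\int|v-v_1|F(v_1)\,dv_1,
\]
where $v',v_1'=\frac12(v+v_1\pm|v-v_1|\sigma)$, $\sigma\in\mathbb S^2$,
and $\kappa>0$ is arbitrary. The {\sf mass}, {\sf energy} and
{\sf angular momentum},
\[
\sM=\int_\cO F,\qquad
\sE=\frac12\int_\cO|v|^2F-\frac12\int_\Omega\rho_FU_F,\qquad
\sJ=\int_\cO(x\times v)F,
\]
are conserved. The {\sf entropy} $\Phi(F)=-\int_\cO F\log F$ satisfies,
with the usual abbreviations,
\begin{equation}\label{H}
\frac{d}{dt}\Phi(F)\ge\cD(F):=\frac\kappa4\int|v-v_1|(F'F_1'-FF_1)
\log\frac{F'F_1'}{FF_1}\,d\sigma\,dv_1\,dv\,dx\ge0 .
\end{equation}

c) Let $\psi$ be Emden's function,
$\psi''+\frac2r\psi'=e^{-\psi}$, $\psi(0)=\psi'(0)=0$. The isothermal
spheres are
\begin{equation}\label{iso}
\mu_{z,\beta}(x,v)=\frac{z^2}{4\pi\beta}\,e^{-\psi(z|x|)}
\Big(\frac\beta{2\pi}\Big)^{3/2}e^{-\beta|v|^2/2},\qquad z,\beta>0 .
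\end{equation}
The density contrast $e^{\psi(z)}$ increases with $z$. Mass and energy of
$\mu_{z,\beta}$ are given by
\begin{equation}\label{caloric}
\sM=\frac{z\psi'(z)}\beta,\qquad \sE=\lambda(z)\sM^2,\qquad
\lambda(z)=\frac{z^2e^{-\psi(z)}-\frac32z\psi'(z)}{(z\psi'(z))^2}.
\end{equation}
We define $z_A$ as the first zero of $\lambda'$, and
$\lambda_A=\lambda(z_A)$. The numerical values $z_A\approx34.4$,
$e^{\psi(z_A)}\approx709$ and $\lambda_A\approx-0.335$ play no role in the
proofs. Theorems \ref{stability} and \ref{collapse} establish the
following.
\begin{itemize}
\item If $z<z_A$, then $\mu_{z,\beta}$ is stable in a weighted supremum
norm. Solutions that start nearby are global and converge exponentially
to a nearby equilibrium, which may rotate.
\item If $z\ge z_A$, then $\mu_{z,\beta}$ is unstable. Arbitrarily small
perturbations lead to a deviation of fixed size in $L_1(\cO)$.
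\item If $\sJ=0$ and $\sE<\lambda_A\sM^2$, then there is no global
solution with bounded density.
\end{itemize}

d) The known stability results for the Vlasov--Poisson--Boltzmann system
concern states that are spatially homogeneous or nearly so. See Guo
\cite{Gu02} for the torus, Duan and Yang \cite{DY10} for the whole space,
and Cao, Kim and Lee \cite{CKL19} for diffuse reflection. Specular
reflection is treated by Guo \cite{Gu10} without a field, by Kim and Lee
\cite{KL18} with a small prescribed potential of class $C^{2,\gamma}$, and
by Dong, Guo and Ouyang \cite{DGO22} for Landau collisions in a nearly
homogeneous plasma. Kim \cite{Ki14} allows a large prescribed potential on
the torus. Closest in spirit is the work of Esposito, Guo and Marra
\cite{EGM10}, who prove stability and instability in accordance with
thermodynamics for a binary mixture on the line with a smooth interaction
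of finite range. Limit states for repulsive forces were studied by
Desvillettes and Dolbeault \cite{DD91}.
\smallskip

e) Our strategy is taken from the work of Pr\"uss, Simonett and Zacher
\cite{PSZ} on the Stefan problem with surface tension, another system
which has stable states of negative heat capacity. They regard the
equilibria as constrained critical points of the entropy and read off
stability from the derivative of the energy along the family of
equilibria. They then pass to the nonlinear problem by identifying the
neutral directions with the tangent space of that family, and they locate
limit sets by means of the entropy. The function $\lambda$ plays the part
of their reduced energy functional.

Their nonlinear theory rests on parabolic regularity, for which we need a
substitute. The entropy alone is not enough, because it does not control
the potential energy. We use the $L_2$--$L_\infty$ method of Guo
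\cite{Gu10}, which goes back to Vidav \cite{Vi70}. Its usual form requires
differentiating the characteristics with respect to the velocity. This is
not possible here: the field of a bounded density is only log-Lipschitz,
and since gravity points away from the wall, orbits from the interior can
graze it. Proposition \ref{mixing} avoids all Jacobians. Each velocity
average gains a fixed amount of integrability and loses almost no H\"older
regularity, and a fixed number of averages therefore leads from $L_2$ to
$L_\infty$. Smoothing by repeated collisions is familiar for free
transport from the mixture lemma of Liu and Yu \cite{LY04}.

Section 2 contains this estimate, and Section 3 the construction of
solutions. Section 4 deals with the equilibria. Propositions \ref{curve}
and \ref{hessian} are in substance those of \cite{An62,Ka78,LW68,Pa89}; we
give proofs which do not rely on computed curves. The main results are
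proved in Section 5.
\smallskip

f) Three questions are left open. We do not prove uniqueness of solutions;
the theorems hold for every solution in the class in which we prove
existence. We do not decide whether the collapse takes finite or infinite
time. Finally, we do not treat the Landau collision operator, which is the
appropriate one for star clusters.

\section{Transport with Specular Reflection}
Let $\Omega_T=(0,T)\times\Omega$, let $U$ be the potential of a density
$\rho\in L_\infty(\Omega_T)$, and put
\[
D=\partial_t+v\cdot\nabla_x+\nabla U\cdot\nabla_v .
\]
The field $\nabla U$ is bounded and lies in
$L_\infty(0,T;W^1_p(\Omega))$ for all $p<\infty$. We use two known
results.

The first is the linear theory of DiPerna and Lions \cite{DL89a} and
Mischler \cite{Mi00}. Let $q$ and $u_0$ be bounded, and let $a$ be bounded
from below, and bounded for bounded $v$. Then the problem $Du+au=q$,
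$u(0)=u_0$, with specular reflection has a unique bounded weak solution.
It is continuous in $t$ with values in $L_{1,loc}(\bar\cO)$, and it has a
trace for which Green's formula holds. It is renormalized: for
$\gamma\in C^1$ the function $\gamma(u)$ satisfies
$D\gamma(u)=\gamma'(u)Du$ and the reflection law. Hence the comparison
principle and the usual $L_p$-estimates are valid. No decay in $v$ is
needed, since $|v|$ changes at a bounded rate. We write $u=\cS q$ if $a=0$
and $u_0=0$.

The second is the averaging lemma \cite{DL89b}. If
$u,q_0,q_1\in L_2(\R^7)$, $u$ vanishes for $|v|>N$, and
$(\partial_t+v\cdot\nabla_x)u=q_0+{\rm div}_vq_1$, then
\begin{equation}\label{avg}
\Big\|\int u\,dv\Big\|_{H^{1/4}(\R^4)}
\le C_N\big(\|u\|_2+\|q_0\|_2+\|q_1\|_2\big).
\end{equation}
Note that $H^{1/4}(\R^4)\hookrightarrow L_{16/7}(\R^4)$.

Fix an isothermal sphere $\mu_*$ with density $\rho_*$ and potential
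$U_*$. Given $\zeta\in C_c^\infty(\R^3)$ with $0\le\zeta\le1$, we define
an operator on functions $q(t,x)$ by
\[
\cA q=\int\zeta(v)\,\cS(\zeta q)\,dv .
\]

\begin{proposition}\label{mixing}
For all $T$, $\zeta$ and $\delta>0$ there are $\ve,C>0$ such that
$\|\rho-\rho_*\|_\infty\le\ve$ implies
\[
\|\cA^{34}q\|_\infty\le\delta\|q\|_\infty+C\|q\|_2,
\qquad q\in L_\infty(\Omega_T).
\]
\end{proposition}

\begin{proof}
(i) {\em Reduction to smooth fields.} The field $E=\nabla(U-U_*)$
satisfies
\begin{equation}\label{loglip}
|E|\le C\ve,\qquad
|E(t,x)-E(t,y)|\le C\ve|x-y|\big(1+\big|\log|x-y|\big|\big).
\end{equation}
Only these bounds will be used, and they survive mollification of $E$. Let
$\cS_n$ belong to the mollified fields. If $q_n\to q$ weakly$^*$ in
$L_\infty$, then $\cS_nq_n\to\cS q$ weakly$^*$, by uniqueness. So we may
assume that $E$ is smooth. Then $\cS q$ is the time integral of $q$ along
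every orbit whose reflections are finite in number and transversal.

(ii) {\em Removal of grazing orbits.} Consider
\[
I(x,v)=|v|^2-|x\times v|^2-2U_*(x)+2U_*|_{\partial\Omega}.
\]
Since $U_*$ is radial, $I$ is conserved by the motion in the field
$\nabla U_*$. It is also conserved by reflections, and
\begin{equation}\label{I}
|I-(x\cdot v)^2|\le C(1+|v|^2)(1-|x|).
\end{equation}
In terms of the radial and tangential parts of $v$, we have
$I=v_r^2+(1-|x|^2)|v_\perp|^2$ up to a function of $x$. Hence
$\{v\in{\rm supp}\,\zeta:|I|\le2\eta\}$ has measure at most $C\sqrt\eta$,
uniformly in $x$. Choose a smooth $\chi:\R\to[0,1]$ which vanishes on
$[-\eta,\eta]$ and equals $1$ outside $[-2\eta,2\eta]$, and set
\[
\cA_0q=\int\zeta\,\chi(I)\,\cS(\zeta q)\,dv .
\]
Then $\cA-\cA_0$ has norm at most $C\sqrt\eta$ in $L_\infty(\Omega_T)$.

An orbit that contributes to $\cA_0$ has bounded velocity on $[0,T]$, and
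$|\dot I|\le C\ve$ along it. For small $\ve$ it therefore satisfies
$|I|\ge\eta/2$ throughout. By \eqref{I}, $|x\cdot v|\ge\sqrt\eta/2$
whenever it is sufficiently close to the wall. Since $x\cdot v$ has a
bounded derivative between reflections, there are at most $C_\eta$
reflections, all of them transversal. Moreover, for small $\eta'$ the orbit
spends a time at most $C_\eta\eta'$ within distance $\eta'$ of the wall.
Choosing first $\eta$ and then a cut-off function
$\vartheta\in C_c^\infty(\Omega_T)$, $0\le\vartheta\le1$, we can thus make
$\cA-\cA_0\vartheta$ so small that
\[
\|\cA^{34}q-(\cA_0\vartheta)^{34}q\|_\infty\le\delta\|q\|_\infty .
\]
Let $\cT=\vartheta\cA_0$, regarded as an operator on functions on $\R^4$.
As $(\cA_0\vartheta)^{34}=\cA_0\cT^{33}\vartheta$, it suffices to show
that $\cT^{33}:L_2\to L_\infty$ is bounded. From now on constants may
depend on $\eta$ and $\vartheta$.

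(iii) {\em H\"older continuity.} Take two points of ${\rm supp}\,\vartheta$
at a small distance $d$, and follow backward two contributing orbits
$Z=(X,V)$ and $Z'$ which start there with the same velocity. At the earlier
of the two starting times, $|Z-Z'|\le Cd$. As long as neither orbit is
reflected, \eqref{loglip} gives
\[
\Big|\frac{d}{ds}|Z-Z'|\Big|\le C(1+\ve|\log d|)\,(|Z-Z'|+d).
\]
Suppose one orbit reaches the wall when $|Z-Z'|=d_1$ is small. By
transversality the other one does so within time $Cd_1$, and after both
reflections $|Z-Z'|\le Cd_1$. The number of reflections is bounded.
Consequently $|Z-Z'|\le Cd^{1-C\ve}$, except for a set of times of measure
at most $Cd^{1-C\ve}$. It follows that $\cT$ maps $C^{0,\alpha}$
boundedly into $C^{0,\alpha(1-C\ve)}$ for $0<\alpha\le1$. For small $\ve$
we obtain that
\begin{equation}\label{holder}
\cT^{32}:C^{0,1}(\R^4)\to C^{0,1/2}(\R^4)\quad\text{is bounded.}
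\end{equation}

(iv) {\em Gain of integrability.} The function
$u=\vartheta\zeta\chi(I)\cS(\zeta q)$ has compact support in
$\Omega_T\times\R^3$, and $\|u\|_2+\|Du\|_2\le C\|q\|_2$. By \eqref{avg},
$\cT$ maps $L_2$ into $H^{1/4}\hookrightarrow L_{16/7}$. It is also bounded
in $L_\infty$. By interpolation it maps $L_p$ into $L_{8p/7}$ for all
$p\ge2$, and so
\begin{equation}\label{gain}
\cT^{32}:L_2\to L_p\quad\text{is bounded for }p=2(8/7)^{32}>128 .
\end{equation}

(v) {\em Conclusion.} Let $\|q\|_2\le1$, and let $\cT q=\sum_{j\ge0}q_j$
be the Littlewood--Paley decomposition in $\R^4$. Then
$\|q_j\|_2\le C2^{-j/4}$, and $\|q_j\|_{C^{0,1}}\le C2^{3j}$ by Bernstein's
inequality. Averaging over balls of radius $r$ shows that
\[
\|\phi\|_\infty\le Cr^{-4/p}\|\phi\|_p+r^{1/2}\|\phi\|_{C^{0,1/2}} .
\]
With $r=2^{-8j}$, \eqref{holder} and \eqref{gain} yield
$\|\cT^{32}q_j\|_\infty\le C2^{(32/p-1/4)j}+C2^{-j}$. This is summable,
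and the proof is complete.
\end{proof}

\section{Local Existence}
Fix $\theta>0$ and write $\jap v=(1+|v|^2)^{1/2}$. The state space is
\[
X=\{F:\ \|F\|:=\|w_0F\|_{L_\infty(\cO)}<\infty\},\qquad
w_0=\jap v^4e^{\theta|v|^2}.
\]
A {\em solution} on $[0,T]$ is a nonnegative weak solution of \eqref{VPB}
for which $\|F(t)\|$ is bounded. We first note that
\begin{equation}\label{Qplus}
\|Q^+(F,G)\|\le C\|F\|\|G\| .
\end{equation}
Indeed, $|v'|^2+|v_1'|^2=|v|^2+|v_1|^2$ implies
\[
\frac{w_0(v)}{w_0(v')w_0(v_1')}
\le Ce^{-\theta|v_1|^2}\big(\jap{v'}^{-4}+\jap{v_1'}^{-4}\big),
\]
and the integral of the last factor with respect to $\sigma$ is at most
$C\jap{v-v_1}^{-2}$.

Thus the linear theory applies to solutions. They belong to
$C([0,T];L_1(\cO))$, so $\|F(t)\|$ is lower semicontinuous. Green's formula
and renormalization justify the usual derivation of the conservation laws
and of \eqref{H} in integrated form. They also give
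\begin{equation}\label{cont}
\partial_t\rho_F+{\rm div}\,j_F=0\quad\text{in }(0,T)\times\R^3,
\qquad\text{hence}\quad\|\partial_tU_F\|_\infty\le C\|j_F\|_\infty .
\end{equation}
For a potential $U\ge0$ and a constant $k\ge1+\sup U$ we use the weight
\begin{equation}\label{weight}
w=s^2e^{\theta s},\qquad s=|v|^2+2(k-U).
\end{equation}
It is comparable with $w_0$, with constants depending only on $k$ and
$\theta$. It obeys the reflection law, and $|Dw|\le C|\partial_tU|w$.

\begin{theorem}\label{local}
For every nonnegative $F_0\in X$ there is a solution of \eqref{VPB} on
some interval $[0,T]$. Every solution extends to a maximal one, defined on
$[0,t_*)$. If $t_*<\infty$, then $\|F(t)\|$ is unbounded.
\end{theorem}

\begin{proof}
Let $\cC$ be the set of all $G$ on $(0,T)\times\cO$ with
$0\le G\le A/w_0$ which solve
\[
(\partial_t+v\cdot\nabla_x)G=q_0+{\rm div}_vq_1,\qquad G(0)=F_0,
\]
for some $|q_0|,|q_1|\le A'\jap v/w_0$. The equation is understood weakly,
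with test functions that obey the reflection law. The set $\cC$ is convex,
and compact and metrizable in the weak$^*$ topology. As in \eqref{cont},
$|\partial_tU_G|\le C(A+A')$. For small $T$ we may therefore use
\eqref{weight} with $U=U_G$ and $k=2+\sup U_{F_0}$.

For $G\in\cC$ let $F\ge0$ solve $DF+\nu(G)F=Q^+(G,G)$, $F(0)=F_0$, with
$U=U_G$. By comparison and \eqref{Qplus},
\[
\|F(t)\|\le C_ke^{C(A+A')T}\big(\|F_0\|+TA^2\big).
\]
We choose $A=4C_k\|F_0\|$, then $A'=CA^2$ with $C$ large, and then $T$
small, and obtain $F\in\cC$. The same construction with $G\equiv F_0$ shows
that $\cC\ne\emptyset$.

Let $G_n\to G$ in $\cC$. By \eqref{avg} the velocity averages of $G_n$
converge in $L_2(\Omega_T)$. Hence $\nabla U_{G_n}$ and $\nu(G_n)$ converge
in $L_{2,loc}$, and $G_n(v)G_n(v_1)\to G(v)G(v_1)$ weakly$^*$. The latter
gives $Q^+(G_n,G_n)\to Q^+(G,G)$ weakly$^*$. By uniqueness for the linear
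problem, the map $G\mapsto F$ is continuous. The Schauder--Tychonoff theorem
provides a fixed point.

Maximal solutions exist by Zorn's lemma. If $t_*<\infty$ and $\|F(t)\|$ is
bounded, then $F(t)$ converges in $L_1$ to an element of $X$ as $t\to t_*$,
and the solution can be continued.
\end{proof}

\section{Equilibria}
By an {\em equilibrium} we mean a function
\begin{equation}\label{equi}
\mu=\exp\Big(\alpha-\beta\big(\tfrac12|v|^2-U_\mu\big)
+\omega\cdot(x\times v)\Big)
\quad\text{with}\quad(\omega\times x)\cdot\nabla U_\mu=0
\end{equation}
and bounded density, where $\alpha\in\R$, $\beta>0$, $\omega\in\R^3$. It is
a stationary solution of \eqref{VPB}. At each $x$ it is a Maxwellian with
bulk velocity $\bar v=\omega\times x/\beta$.

\begin{proposition}\label{radial}
The equilibria with $\omega=0$ are the isothermal spheres \eqref{iso}.
\end{proposition}

\begin{proof}
We have $\rho=Ce^{\beta U}$ in $\Omega$, and use moving planes in the
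integral form of \cite{CLO06}. For $\tau>0$ let $\Sigma=\{x_1>\tau\}$, let
$x^\tau$ be the mirror image of $x$ in $\partial\Sigma$, and let
$W(x)=U(x)-U(x^\tau)$. Then
\[
W(x)=\int_\Sigma\Big(\frac1{|x-y|}-\frac1{|x^\tau-y|}\Big)
\big(\rho(y)-\rho(y^\tau)\big)\,dy,\qquad x\in\Sigma,
\]
and the kernel is positive. Let $A_\tau=\{y\in\Sigma\cap\Omega:W(y)>0\}$.
In $\Sigma$ we have $\rho(y)-\rho(y^\tau)\le CW(y)1_{A_\tau}(y)$, so
$\sup_{A_\tau}W\le C|A_\tau|^{2/3}\sup_{A_\tau}W$. Thus $A_\tau$ is empty as
soon as its measure is small. If $A_\tau$ is empty, then $W<0$ in $\Sigma$,
because $\rho(y)=0<\rho(y^\tau)$ on a set of positive measure. Then
$|A_{\tau'}|$ is small for $\tau'$ near $\tau$. The set of $\tau$ with
$A_\tau=\emptyset$ is therefore open and closed in $(0,\infty)$, and it
contains $[1,\infty)$. Letting $\tau\to0$ and varying the direction, we see
that $U$ is radial. The equation $-\Delta U=4\pi\rho$ now gives
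$\beta(U(0)-U(x))=\psi(z|x|)$ with $z^2=4\pi\beta\rho(0)$. The converse is
immediate.
\end{proof}

\subsection{Conservation of energy}
Set $\ea=z\psi'(z)$ and $\eb=z^2e^{-\psi(z)}$. The mass of $\mu_{z,\beta}$
is $\ea/\beta$. Testing $\nabla\rho=\beta\rho\nabla U$ with $x$ shows that
its potential energy is $(\eb-3\ea)/\beta^2$. Its kinetic energy is
$3\ea/(2\beta^2)$, and \eqref{caloric} follows.

\begin{proposition}\label{curve}
The function $\lambda$ has critical points, and all of them are
nondegenerate. At the first one, $z_A$, it attains its global minimum.
\end{proposition}

\begin{proof}
As $z\to0$ we have $\lambda\sim9/(2z^2)$ and $\lambda'<0$. With a dot for
$z\,d/dz$,
\[
\dot\ea=\eb-\ea,\qquad\dot\eb=\eb(2-\ea).
\]
The function $\frac12(\ea-2)^2+\eb-2\log\eb$ has derivative $-(\ea-2)^2$,
so the orbit tends to $(2,2)$. This point is a focus, with eigenvalues
$(-1\pm i\sqrt7)/2$, and the gradient of
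$\lambda=(\eb-\frac32\ea)/\ea^2$ does not vanish there. Hence
$\lambda+\frac14$ tends to zero and changes sign infinitely often.

With $\eu=\eb/\ea$ one finds $\dot\eu=3\eu-\eb-\eu^2$ and
$\dot\lambda=-N/(2\ea)$, where $N=4\eu^2-11\eu+3+2\eb$. On the curve $N=0$,
\[
\dot N=\frac{(\eu-1)(10\eu^2-12\eu+9)}{2\eu},\qquad
\lambda=\frac{\eu(2\eu-3)}{11\eu-3-4\eu^2},\qquad
\frac{d\lambda}{d\eu}=\frac{10\eu^2-12\eu+9}{4\eb^2}>0 .
\]
The value $\eu=1$ corresponds to the focus, which is never reached. So all
critical points are nondegenerate, and the local minima are the crossings of
the arc $\{N=0,\ \eb>0,\ \eu<1\}$. This arc is transversal to the flow, and
a planar orbit crosses a transversal arc in monotone order. Since the
crossings tend to $\eu=1$, the values of $\eu$, and with them those of
$\lambda$, increase from one minimum to the next.
\end{proof}

\subsection{The second variation of the entropy}
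Let $\mu_*=\mu_{z_*,\beta_*}$ and $\cH=\frac12|v|^2-U_*$. For a suitable
constant $c$, $\mu_*$ is a critical point of $-\Phi+\beta_*\sE-c\sM$, and
the second variation is
\begin{equation}\label{Q}
\cQ_*(g)=\int_\cO\frac{g^2}{\mu_*}-\beta_*\int_\Omega\rho_gU_g .
\end{equation}
The last term is a compact form on $H=L_2(\cO,\mu_*^{-1}dx\,dv)$. The
linearized conservation laws define the subspace
\[
H_0=\Big\{g\in H:\ \int_\cO g=\int_\cO\cH g=0,\quad
\int_\cO(x\times v)g=0\Big\}.
\]
The kernel $\cN$ of the restriction of $\cQ_*$ to $H_0$ consists of those
$g\in H_0$ for which
\begin{equation}\label{kernel}
g=\mu_*\big(\beta_*U_g+\alpha_1+\alpha_2\cH+\omega\cdot(x\times v)\big)
\end{equation}
with some constants $\alpha_1,\alpha_2,\omega$.

\begin{proposition}\label{hessian}
\begin{itemize}
\item[(i)] $\cN\ne\{0\}$ if and only if $\lambda'(z_*)=0$.
\item[(ii)] If $z_*<z_A$, then $\cQ_*$ is coercive on $H_0$.
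\item[(iii)] If $z_*>z_A$, then $\cQ_*$ takes negative values on $H_0$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $g\in\cN$. The constraint on the angular momentum gives $\omega=0$.
Let $y(r)$ be the coefficient of a spherical harmonic of degree $l\ge1$ in
$U_g$. Using the Dirichlet-to-Neumann operator of the exterior of $\Omega$,
we obtain
\[
-(r^2y')'+l(l+1)y=4\pi\beta_*\rho_*r^2y,\qquad y'(1)=-(l+1)y(1),
\]
and $y=O(r^l)$ at the origin. The function $y_1=-U_*'>0$ solves the
differential equation with $l=1$, and $y_1'(1)=-2y_1(1)+4\pi\rho_*(1)$. We
test the two equations with $y$ and $y^2/y_1$ and subtract, to the result
\[
\int_0^1\Big(r^2y_1^2\big|(y/y_1)'\big|^2+(l^2+l-2)y^2\Big)dr
+\Big(l-1+\frac{4\pi\rho_*(1)}{y_1(1)}\Big)y(1)^2=0 .
\]
Hence $y=0$, and $U_g$ is radial.

A solution of \eqref{kernel} with $\omega=0$ and radial $U_g$ has the form
$g=\mu_*(\phi(r)+\alpha_2|v|^2/2)$, where
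$-\Delta\phi=4\pi\rho_*(\beta_*\phi+\alpha_2/2)$. It is determined by
$\phi(0)$ and $\alpha_2$. Differentiating \eqref{equi} shows that
$\partial_z\mu_{z,\beta}$ and $\partial_\beta\mu_{z,\beta}$ are two
independent solutions of this kind, so they span all of them. A nontrivial
combination lies in $H_0$ exactly if the Jacobian of $(\sM,\sE)$ with respect
to $(z,\beta)$ vanishes. By \eqref{caloric} this Jacobian is
$\lambda'(z)\sM^3/\beta$.

(ii), (iii) Let $m$ be the infimum of $\cQ_*$ on the unit sphere of $H_0$.
Put $g=\sqrt{\mu_*}f$ and rescale $x$ by $z_*$ and $v$ by $\sqrt{\beta_*}$.
With $n=(2\pi)^{-3/4}e^{-\psi(|x|)/2-|v|^2/4}$, the form becomes
\[
\int f^2-\iint\frac{(nf)(x,v)\,(nf)(y,v_1)}{4\pi|x-y|}
\quad\text{on }L_2(B_{z_*}\times\R^3).
\]
The constraints say that $f$ is orthogonal to $n$,
$(\frac12|v|^2+\psi(|x|))n$ and $(x\times v)n$. Thus $m=m(z_*)$ is a
continuous function of $z_*$ which tends to $1$ as $z_*\to0$. It is
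nonincreasing, as one sees by extending $f$ by zero. If $m(z_*)=0$, the
infimum is attained by compactness, and $\cN\ne\{0\}$. By (i), $m>0$ on
$(0,z_A)$ and $m(z_A)=0$. The zeros of $\lambda'$ are isolated, so $m<0$ on
$(z_A,\infty)$.
\end{proof}

\subsection{The manifold of equilibria}
\begin{proposition}\label{manifold}
Let $\lambda'(z_*)\ne0$ and $\theta<\beta_*/2$. Then there is a $C^1$-map
with values in $X$, defined near the mass, energy and angular momentum of
$\mu_*$ and taking the value $\mu_*$ there, which assigns to each triple
$(\sM,\sE,\sJ)$ an equilibrium with these invariants.
\end{proposition}

\begin{proof}
For $(V,\alpha,\beta,\omega)\in C(\bar\Omega)\times\R^5$ let $\mu$ be the
exponential in \eqref{equi} with $V$ in place of $U_\mu$. Consider the map
\[
(V,\alpha,\beta,\omega)\mapsto\big(V-U_\mu,\sM(\mu),\sE(\mu),\sJ(\mu)\big).
\]
Its derivative at the point corresponding to $\mu_*$ is a compact
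perturbation of the identity. For an element of the kernel, the variation $g$
of $\mu$ lies in $\cN=\{0\}$. Then the variation $U_g$ of $V$ vanishes, and
so do those of $\alpha,\beta,\omega$. Hence the map is a local
diffeomorphism. By local uniqueness, $V$ and $\omega$ are invariant under all
rotations that fix $\sJ$. This gives $(\omega\times x)\cdot\nabla V=0$.
\end{proof}

\section{Nonlinear Stability and Instability of Equilibria}
Three propositions precede the main theorem. Two of them use the following
classical observation. For $P=a+b\cdot v+e|v|^2$, with coefficients in
$L_{1,loc}(\Omega_1)$,
\begin{equation}\label{poly}
\begin{split}
(\partial_t+v\cdot\nabla_x)P&=\partial_ta+(\partial_tb+\nabla a)\cdot v\\
&\quad+(\partial_te\,{\rm Id}+\nabla^sb):v\otimes v+|v|^2v\cdot\nabla e,
\end{split}
\end{equation}
where $\nabla^s$ is the symmetric gradient. If the terms of degree two and
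three vanish, then
\begin{equation}\label{killing}
e=e(t),\qquad b=-\dot e(t)x+b_0(t)+\omega(t)\times x,
\end{equation}
with locally integrable $\dot e,b_0,\omega$. If $b$ is tangent to
$\partial\Omega$, then $\dot e=0$ and $b_0=0$. Tangency will follow from
\eqref{cont}. Indeed, if $j\in L_{1,loc}(0,1;C(\bar\Omega))$, then smooth
time averages of $j$ are continuous on $\bar\Omega$ and have integrable
divergence in $\R^3$, so that $j\cdot x=0$ on $\partial\Omega$.

Fix $\mu_*=\mu_{z_*,\beta_*}$ and $\theta\in(\beta_*/4,\beta_*/2)$. Let $\mu$
be an equilibrium, $F$ a solution, and $g=F-\mu$. We consider time intervals
$[0,t]$ on which
\begin{equation}\label{small}
\|\mu-\mu_*\|\le\ve,\qquad\|g(s)\|\le\ve\quad\text{for }0\le s\le t .
\end{equation}
The parameters of $\mu$ are then close to those of $\mu_*$, and all constants
below are uniform for small $\ve$. Let $D$ be formed with $U=U_F$, and put
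$Lg=-Q(\mu,g)-Q(g,\mu)$. Then
\begin{equation}\label{g}
Dg+Lg=Q(g,g)+\beta\mu\,(v-\bar v)\cdot\nabla U_g .
\end{equation}
We write $(\cdot|\cdot)$ and $|\cdot|_0$ for the inner product and norm of
$L_2(\cO,\mu^{-1}dx\,dv)$, and $|g|_{\pm1}=|\jap v^{\pm1/2}g|_0$. We decompose
$g=\mu P+g^\perp$ orthogonally, with $P$ as in \eqref{poly}. The operator $L$
is symmetric and annihilates $\mu P$. The standard estimates for hard spheres
\cite{CIP94,GPS88}, applied at each $x$, read
\begin{equation}\label{coll}
(Lg|g)\ge c|g^\perp|_1^2,\qquad|Lg|_{-1}\le C|g^\perp|_1,\qquad
|Q(g,g)|_{-1}\le C\|g\|\,|g|_1 .
\end{equation}
In the last one we have used $\sup_x\int g^2\mu^{-1}dv\le C\|g\|^2$, which
holds since $\theta>\beta/4$.

\begin{proposition}\label{L2}
Let $z_*<z_A$. There are $\ve,c,C>0$ such that, if \eqref{small} holds and $F$
has the mass, energy and angular momentum of $\mu$, then
\[
|g(t)|_0\le Ce^{-ct}|g(0)|_0 .
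\]
\end{proposition}

\begin{proof}
(i) {\em The Lyapunov functional.} Let
$\cQ(g)=|g|_0^2-\beta\int\rho_gU_g$. The mass and angular momentum of $g$
vanish, and
\[
\int_\cO\big(\tfrac12|v|^2-U_\mu\big)g=\frac12\int_\Omega\rho_gU_g=O(|g|_0^2).
\]
In the variable $g/\sqrt\mu\in L_2(\cO)$, the form $\cQ$ and these linear
constraints depend continuously on $\mu$. By Proposition \ref{hessian}(ii),
$\cQ(g)$ is therefore comparable with $|g|_0^2$ for small $\ve$.

Since $D\mu=-\beta\mu(v-\bar v)\cdot\nabla U_g$, equation \eqref{g} yields
\[
\frac d{dt}|g|_0^2=2(Q(g,g)-Lg|g)
+2\beta\int_\Omega(j_g-\rho_g\bar v)\cdot\nabla U_g
+\beta\int_\cO(v-\bar v)\cdot\nabla U_g\,\frac{g^2}\mu .
\]
Here $\int\rho_g\bar v\cdot\nabla U_g=0$, because a body exerts no torque on
itself, and $2\int j_g\cdot\nabla U_g=\frac d{dt}\int\rho_gU_g$ by
\eqref{cont}. Using \eqref{coll} and $|g|_1\le|g^\perp|_1+C|g|_0$, we obtain
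\begin{gather}
\frac d{dt}\cQ(g)\le-c|g^\perp|_1^2+C\ve|g|_0^2,\label{dQ}\\
-C|g^\perp|_1^2-C|g|_0^2\le\frac d{dt}|g|_0^2\le C|g|_0^2 .\label{dg}
\end{gather}
We claim that there is $\delta>0$ such that, for small $\ve$ and $t\ge1$,
\begin{equation}\label{obs}
\int_0^1|g^\perp|_1^2\,ds\ge\delta|g(0)|_0^2 .
\end{equation}
Together with \eqref{dQ} and \eqref{dg} this gives
$\cQ(g(1))\le(1-c)\cQ(g(0))$, and the proposition follows by iteration.

(ii) {\em Compactness.} As in \cite{Gu02}, we argue by contradiction. If
\eqref{obs} fails, there are $\mu_n$ and $F_n$ with $\ve_n\to0$ such that
$g_n=(F_n-\mu_n)/|F_n(0)-\mu_n|_0$ satisfies
$\int_0^1|g_n^\perp|_1^2\,ds\to0$. Write $g_n=\mu_nP_n+g_n^\perp$, and let
$p_n=(a_n,b_n,e_n)$ be the coefficients of $P_n$. By \eqref{dg}, $|g_n(s)|_0$
is bounded above and away from zero on $[0,1]$ for large $n$. Hence so is the
norm of $p_n$ in $L_2(\Omega_1)$.

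By \eqref{g} and \eqref{coll}, for every $\phi\in C_c^\infty(\R^3)$ the
function $\int\phi\,(\partial_t+v\cdot\nabla_x)(g_n/\mu_n)\,dv$ is bounded in
$L_2(\Omega_1)$. The contribution of $g_n^\perp$ to it tends to zero in
$H^{-1}(\Omega_1)$. So the four coefficients in \eqref{poly},
\[
\partial_ta_n,\qquad\partial_tb_n+\nabla a_n,\qquad
\partial_te_n\,{\rm Id}+\nabla^sb_n,\qquad\nabla e_n,
\]
are relatively compact in $H^{-1}(\Omega_1)$. Every third derivative of $p_n$
with respect to $(t,x)$ is a linear combination of second derivatives of these
expressions. To see this, note that $\nabla^2b_n$ is a combination of
derivatives of $\nabla^sb_n$, hence of first derivatives of the last two
expressions. The first two give $\partial_t^2b_n$. This accounts for all third
derivatives of $b_n$, and then for $\nabla^3a_n$ and $\partial_t^3e_n$. Now
Ne\v cas' inequality \cite{Ne66} on the Lipschitz domain $\Omega_1$,
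\[
\|p\|_{L_2}\le C\big(\|\nabla_{t,x}^3p\|_{H^{-3}}+\|p\|_{H^{-3}}\big),
\]
shows that a subsequence of $p_n$ converges in $L_2(\Omega_1)$ to some
$(a,b,e)\ne0$.

(iii) {\em The limit.} Let $P$ be the corresponding polynomial and
$g=\mu_*P$. Then $g(s)\in H_0$ for a.e.\ $s$, the function $g$ satisfies the
continuity equation in \eqref{cont}, and passing to the limit in \eqref{g}
gives
\[
(\partial_t+v\cdot\nabla_x)P+(b+2ev)\cdot\nabla U_*
=\beta_*v\cdot\nabla U_g .
\]
Thus \eqref{killing} holds. Since $j_g=\rho_*b/\beta_*$, the field $b$ is
tangent to $\partial\Omega$, so $b=\omega(s)\times x$. The angular momentum of
$g$ vanishes, whence $b=0$. The terms of degree one now say that
$a+2eU_*-\beta_*U_g$ is independent of $x$. This means that $g(s)$ satisfies
\eqref{kernel}. By Proposition \ref{hessian}(i), $g=0$, a contradiction.
\end{proof}

The next estimate holds for every $z_*$.

\begin{proposition}\label{Linfty}
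There are $\ve,c,C,C_1>0$ with the following properties.
\begin{itemize}
\item[(i)] If \eqref{small} holds and $t<t_*$, then
$\|g(t')\|\le C_1\|g(t)\|$ for all $t'>t$ sufficiently close to $t$.
\item[(ii)] If \eqref{small} holds, then
\[
\|g(t)\|\le Ce^{-ct}\|g(0)\|+C\sup_{0\le s\le t}e^{-c(t-s)}|g(s)|_0 .
\]
\end{itemize}
\end{proposition}

\begin{proof}
Let $w$ be the weight \eqref{weight} with $U=U_F$ and $k=3+\sup U_*$. It is
admissible on $[0,t]$ and, by \eqref{cont}, slightly beyond. Set $h=wg$ and
$Kg=Q^+(\mu,g)+Q^+(g,\mu)-\mu\nu(g)$. Then
\begin{equation}\label{h}
Dh+\big(\nu(F)-Dw/w\big)h=wK(h/w)+R,
\end{equation}
where $R=wQ^+(g,g)+\beta w\mu(v-\bar v)\cdot\nabla U_g$. Since
$\partial_tU_F=\partial_tU_g$, we have $|Dw|\le C\|g\|w$. By \eqref{Qplus} and
$\|\nabla U_g\|_\infty\le C\|\rho_g\|_4$,
\begin{equation}\label{R}
|R|\le C\|g\|^2+C\|g\|^{1/2}|g|_0^{1/2}.
\end{equation}

Let $\xi=|v-v_1|$ and $\xi'=(|v-\bar v|^2-|v_1-\bar v|^2)/\xi$. By Hilbert's
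formula \cite{CIP94}, the kernel of $\mu^{-1/2}K\mu^{1/2}$ is bounded by
$C(\xi+\xi^{-1})e^{-\beta(\xi^2+\xi'^2)/8}$. Passing to $wKw^{-1}$ multiplies
it by at most $Ce^{C\xi+(\theta-\beta/4)\xi\xi'}$. As
$|\theta-\beta/4|<\beta/4$, the kernel of $wKw^{-1}$ is bounded by
\begin{equation}\label{grad}
\ell(v,v_1)=C\xi^{-1}e^{-c(\xi^2+\xi'^2)},\qquad\text{and}\quad
\int\ell(v,v_1)\,dv_1\le\frac C{\jap v};
\end{equation}
compare \cite{Gu10}. Since $\nu(F)\ge0$ and $\|g\|$ is locally bounded,
assertion (i) follows from \eqref{h} and Gronwall's lemma.

Under \eqref{small} we have $\nu(F)-Dw/w\ge\nu_0>0$. Fix $T$ and work on
$[0,\tau]$ with $\tau\le\min\{t,T\}$. Proposition \ref{mixing} applies on this
interval with constants independent of $\tau$, since we may extend $\rho_F$ by
$\rho_*$ and all sources by zero. Let $\cP q$ be the solution $u$ of
$Du+\nu_0u=\int\ell q\,dv_1$, $u(0)=0$. The operator $\cP$ is positive, and its
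norm in $L_\infty$ is bounded independently of $T$. By comparison,
\[
|h|\le e^{-\nu_0s}\|h(0)\|_\infty+\nu_0^{-1}\sup|R|+\cP|h|,\qquad
\cP^je^{-\nu_0s}\le(Cs)^je^{-\nu_0s}.
\]
Inserting the first inequality into itself, we arrive at
\begin{equation}\label{iter}
|h|\le C_0e^{-\nu_0s/2}\|h(0)\|_\infty+C\sup|R|+\cP^{35}|h|,
\end{equation}
with $C_0\ge1$ independent of $T$.

Let $\cP_N$ be defined like $\cP$, with $\ell$ restricted to
$|v|,|v_1|\le N$ and $\xi\ge1/N$. By \eqref{grad}, $\cP_N\to\cP$ in the
operator norm of $L_\infty$, uniformly in $\mu$ and $F$. If $\zeta=1$ on $B_N$,
then
\[
\cP_N^{35}|h|\le C_N\,\cS\Big(\zeta\,\cA^{34}\int\zeta|h|\,dv\Big).
\]
Given $\delta>0$, we first choose $N$, and then use Proposition \ref{mixing}
and \eqref{R}. For small $\ve$, \eqref{iter} becomes
\[
\|h(s)\|_\infty\le C_0e^{-\nu_0s/2}\|h(0)\|_\infty
+\delta\sup_{[0,\tau]}\|h\|_\infty+C_{T,\delta}\sup_{[0,\tau]}|g|_0 .
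\]
Take $T$ with $C_0e^{-\nu_0T/2}\le\frac14$, and $\delta=1/(8C_0)$. Then
\[
\sup_{[0,\tau]}\|h\|_\infty\le2C_0\|h(0)\|_\infty+C\sup_{[0,\tau]}|g|_0,
\]
and if $\tau=T$, also
$\|h(T)\|_\infty\le\frac12\|h(0)\|_\infty+C\sup_{[0,T]}|g|_0$. Repeating this
on consecutive intervals of length $T$ proves (ii).
\end{proof}

We now identify limit states. Here $\theta>0$ is arbitrary, and no smallness is
assumed.

\begin{proposition}\label{limit}
Let $F$ be a global solution with $\sM>0$, $\sJ=0$ and
$\sup_t\|\rho_F(t)\|_\infty<\infty$. Then there is an isothermal sphere
$\mu_\infty$ with
\begin{equation}\label{lim}
\sM(\mu_\infty)=\sM(F_0),\qquad\sE(\mu_\infty)\le\sE(F_0),\qquad
\Phi(\mu_\infty)\ge\Phi(F_0).
\end{equation}
If $\|F(t)-\mu_*\|\le\ve$ for all $t$, then in addition
$\|\mu_\infty-\mu_*\|\le\ve$ and $\sE(\mu_\infty)=\sE(F_0)$.
\end{proposition}

\begin{proof}
(i) {\em Compactness.} The potential energy is bounded, hence so is the kinetic
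energy. By \eqref{H}, $\int F|\log F|$ is bounded and
$\int_0^\infty\cD(F)\,dt<\infty$. A subsequence of $F_n=F(n+\cdot)$ thus
converges weakly in $L_1((0,1)\times\cO)$ to some $G$. Since
$\int|v-v_1|FF_1$ is bounded, the Cauchy--Schwarz inequality gives
\begin{equation}\label{diss}
|v-v_1|\,(F_n'F_{n,1}'-F_nF_{n,1})\to0\quad\text{in }L_1 .
\end{equation}
In particular $Q(F_n,F_n)\to0$ in $L_1$. Let $u_n^k$ solve $Du=0$ with
$U=U_{F_n}$ and $u(0)=\min\{F_n(0),k\}$, $k\ge2$. Then $0\le u_n^k\le k$ and
\begin{equation}\label{trunc}
\sup_{0\le t\le1}\|F_n(t)-u_n^k(t)\|_1\le\frac C{\log k}+\|Q(F_n,F_n)\|_1 .
\end{equation}
Applying \eqref{avg} locally to $u_n^k$, we see that the velocity averages of
$F_n$, including $\rho_{F_n}$, converge in $L_1(\Omega_1)$. Being bounded, they
converge in every $L_p$, $p<\infty$. Hence the fields and the potential energies
converge, and $F_nF_{n,1}\to GG_1$ in the sense of measures.

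The limit satisfies the continuity equation. For a.e.\ $t$, the function $G(t)$
has zero angular momentum and, by semicontinuity, all the properties asserted
for $\mu_\infty$. It remains to show that $G(t)$ is an isothermal sphere.

(ii) {\em The limit is a positive Maxwellian.} Let $D$ be formed with $U_G$. The
weak limits of $u_n^k$ are bounded solutions of $Du=0$, and by \eqref{trunc}
they tend to $G$ in $L_1$ as $k\to\infty$. Therefore $D\gamma(G)=0$ for bounded
$\gamma\in C^1$, and by pointwise approximation also for indicator functions of
intervals. By \eqref{diss}, $G'G_1'=GG_1$. So for a.e.\ $(t,x)$ the function
$G(t,x,\cdot)$ is a Maxwellian or vanishes \cite{CIP94}. The indicator function
of $\{G>0\}$ is thus a solution of $Du=0$ which does not depend on $v$, and it
must be constant. Hence $\log G=a+b\cdot v+e|v|^2$, with measurable
coefficients and $e<0$.

(iii) {\em Integrability of the coefficients.} We use De Giorgi's iteration. Let
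$p=|a|+|b|+|e|$, and let $u_k$ be the indicator function of $\{|\log G|>k\}$. For
$|v|\le1$ we have $u_k\le1_{\{p>k\}}$. Conversely, by compactness of the set of
normalized polynomials, there is $\Lambda>1$ such that $p(t,x)>\Lambda k$ implies
$u_k(t,x,\cdot)=1$ on at least half of the ball $|v|\le\frac12$. Consider
concentric balls $B^j\Subset\Omega_1$ of radii $r(1+2^{-j})$, and let $A_j$ be the
measure of $B^j\cap\{p>\Lambda^jk\}$. Applying \eqref{avg} to a cut-off of
$u_{\Lambda^jk}$ yields
\[
A_{j+1}^{7/16}\le C2^jA_j^{1/2},
\]
with $C$ independent of $j$ and $k$. Consequently $A_j\le(C'A_0)^{(8/7)^j}$. For
large $k$ we have $C'A_0<1$, and $\sum\Lambda^jA_j<\infty$. Thus
$p\in L_{1,loc}(\Omega_1)$, and $D\log G=0$ follows by truncation.

(iv) {\em Conclusion.} By \eqref{poly} we obtain \eqref{killing} and
\begin{equation}\label{hydro}
\partial_tb+\nabla(a+2eU_G)=0 .
\end{equation}
So $a+2eU_G$ is a polynomial in $x$, and $\rho_G(t)$ is positive and continuous on
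$\bar\Omega$ for a.e.\ $t$. The bound on the kinetic energy keeps $e(t)$ away from
zero. Hence $j_G=\rho_Gb/(2|e|)$ lies in $L_{1,loc}(0,1;C(\bar\Omega))$, and $b$ is
tangent to $\partial\Omega$. It follows that $b=\omega(t)\times x$, and $\sJ=0$
forces $\omega=0$. By \eqref{hydro}, $G(t)$ has the form \eqref{equi} with
$\beta=-2e$, and Proposition \ref{radial} applies.
\end{proof}

\begin{theorem}\label{stability}
Let $\kappa>0$, let $\mu_*=\mu_{z_*,\beta_*}$ be an isothermal sphere, and let
$\beta_*/4<\theta<\beta_*/2$.
\begin{itemize}
\item[(a)] If $z_*<z_A$, then $\mu_*$ is stable. More precisely, there are
$\delta,c,C>0$ such that for every $F_0\ge0$ with $\|F_0-\mu_*\|\le\delta$, every
maximal solution of \eqref{VPB} is global and satisfies
\[
\|\mu-\mu_*\|+e^{ct}\|F(t)-\mu\|\le C\|F_0-\mu_*\|,\qquad t\ge0 .
\]
Here $\mu$ is the equilibrium near $\mu_*$ with the mass, energy and angular
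momentum of $F_0$.
\vspace{1mm}
\item[(b)] If $z_*\ge z_A$, then $\mu_*$ is unstable. More precisely, there is
$\ve_0>0$ such that each neighborhood of $\mu_*$ in $X$ contains a smooth
$F_0\ge0$ for which every maximal solution satisfies
\[
\sup_{0\le t<t_*}\|F(t)-\mu_*\|_{L_1(\cO)}\ge\ve_0 .
\]
If $z_*>z_A$, then $F_0$ can be chosen with the mass, energy and angular momentum
of $\mu_*$.
\end{itemize}
\end{theorem}

\begin{proof}
{\bf (a)} Take $\mu$ from Proposition \ref{manifold}, so that
$\|\mu-\mu_*\|+\|g(0)\|\le C\|F_0-\mu_*\|$. As long as \eqref{small} holds,
Propositions \ref{L2} and \ref{Linfty}(ii) give
$\|g(t)\|\le Ce^{-ct}\|F_0-\mu_*\|$. For small $\delta$ this is less than
$\ve/C_1$. By lower semicontinuity and Proposition \ref{Linfty}(i), \eqref{small}
then holds for all $t<t_*$. Theorem \ref{local} yields $t_*=\infty$.
\smallskip

\noindent
{\bf (b)} By Proposition \ref{curve}, $z_*$ is an isolated solution of
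$\lambda(z)=\lambda(z_*)$. In view of \eqref{caloric} we may fix $\ve$ so small
that Proposition \ref{Linfty} applies, and that no other isothermal sphere within
distance $\ve$ of $\mu_*$ has the same mass and energy. Choose
$g_1\in C_c^\infty(\cO)$ with zero mass and angular momentum and with
$\int\cH g_1=1$.

If $z_*=z_A$, let $F_0=\mu_*-sg_1$ with small $s>0$. Then
$\sE(F_0)<\lambda_A\sM(F_0)^2$.

If $z_*>z_A$, Proposition \ref{hessian}(iii) provides $g_0\in H_0$ with
$\cQ_*(g_0)<0$. As $H_0$ has finite codimension, we may take
$g_0\in C_c^\infty(\cO)$. By the implicit function theorem there is
$\tau(s)=O(s^2)$ such that $F_0=\mu_*+sg_0+\tau(s)g_1$ has the same invariants as
$\mu_*$. For small $s>0$ we have $F_0\ge0$ and, by \eqref{Q},
\[
\Phi(F_0)-\Phi(\mu_*)=-\frac{s^2}2\cQ_*(g_0)+O(s^3)>0 .
\]

In either case, suppose that a maximal solution satisfies $\|g(t)\|_1\le\ve_0$
for all $t<t_*$, where $g=F-\mu_*$. Since $\theta>\beta_*/4$, there is $\gamma>0$
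such that $|g|_0\le C\|g\|_1^\gamma$ whenever $\|g\|\le1$. As long as
\eqref{small} holds, Proposition \ref{Linfty}(ii) therefore gives
$\|g(t)\|\le C(s+\ve_0^\gamma)$. We fix $\ve_0$ such that this is less than
$\ve/C_1$ for all small $s$. As in (a), the solution is global and
$\|g(t)\|\le\ve$ for all $t$.

Proposition \ref{limit} now produces an isothermal sphere $\mu_\infty$ within
distance $\ve$ of $\mu_*$, with the mass and energy of $F_0$ and with
$\Phi(\mu_\infty)\ge\Phi(F_0)$. For $z_*=z_A$ this contradicts
$\lambda\ge\lambda_A$. For $z_*>z_A$ the choice of $\ve$ forces
$\mu_\infty=\mu_*$, which contradicts $\Phi(F_0)>\Phi(\mu_*)$.
\end{proof}

\noindent
{\bf The gravothermal catastrophe.} The last result concerns data of arbitrary
size.

\begin{theorem}\label{collapse}
Let $\kappa,\theta>0$, and let $F_0\in X$ be nonnegative with $\sM>0$ and $\sJ=0$.
Suppose that
\[
\sE(F_0)<\lambda_A\,\sM(F_0)^2,
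\]
or, more generally, that no isothermal sphere satisfies \eqref{lim}. Then for every
maximal solution of \eqref{VPB} one of the following holds:
\begin{itemize}
\item[(i)] $t_*<\infty$ and $\limsup_{t\to t_*}\|F(t)\|=\infty$;
\item[(ii)] $t_*=\infty$ and $\limsup_{t\to\infty}\|\rho_F(t)\|_\infty=\infty$.
\end{itemize}
\end{theorem}

\begin{proof}
By \eqref{caloric} and Proposition \ref{curve}, every isothermal sphere satisfies
$\sE\ge\lambda_A\sM^2$. So the first hypothesis implies the second. The assertion
follows from Theorem \ref{local} and Proposition \ref{limit}.
\end{proof}

\begin{remark}
The second hypothesis can be met at every mass and energy. Indeed, for the
isothermal spheres of mass $\sM$ and energy at most $\sE$, the parameter $z$ is
bounded away from zero. So is $\beta=z\psi'(z)/\sM$, and hence their entropies are
bounded above. Now follow Antonov \cite{An62}: place the mass $\sM/4$ uniformly in
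$B_r$ and the rest uniformly in $\Omega$, with Maxwellian velocities at the
temperature which gives the energy $\sE$. This temperature is of order $1/r$, and
the entropy is $\frac34\sM\log(1/r)+O(1)$. For small $r$, and $\theta$ small
accordingly, Theorem \ref{collapse} applies. Thus the spheres of Theorem
\ref{stability}(a) attract all nearby states with the same invariants, but never
all such states.
\end{remark}

\begin{thebibliography}{99}

\bibitem{An62} V.A.~Antonov, Most probable phase distribution in spherical star
systems and conditions for its existence. {\em Vestnik Leningrad. Univ.} {\bf 7}
(1962), 135. English translation in {\em IAU Symposium} {\bf 113} (1985), 525--540.

\bibitem{CKL19} Y.~Cao, C.~Kim, D.~Lee, Global strong solutions of the
Vlasov--Poisson--Boltzmann system in bounded domains. {\em Arch. Ration. Mech.
Anal.} {\bf 233} (2019), 1027--1130.

\bibitem{CIP94} C.~Cercignani, R.~Illner, M.~Pulvirenti, {\em The Mathematical
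Theory of Dilute Gases}. Springer, New York, 1994.

\bibitem{CRS02} P.-H.~Chavanis, C.~Rosier, C.~Sire, Thermodynamics of
self-gravitating systems. {\em Phys. Rev. E} {\bf 66} (2002), 036105.

\bibitem{CLO06} W.~Chen, C.~Li, B.~Ou, Classification of solutions for an integral
equation. {\em Comm. Pure Appl. Math.} {\bf 59} (2006), 330--343.

\bibitem{Co80} H.~Cohn, Late core collapse in star clusters and the gravothermal
instability. {\em Astrophys. J.} {\bf 242} (1980), 765--771.

\bibitem{DD91} L.~Desvillettes, J.~Dolbeault, On long time asymptotics of the
Vlasov--Poisson--Boltzmann equation. {\em Comm. Partial Differential Equations}
{\bf 16} (1991), 451--489.

\bibitem{DL89a} R.J.~DiPerna, P.-L.~Lions, Ordinary differential equations,
transport theory and Sobolev spaces. {\em Invent. Math.} {\bf 98} (1989), 511--547.

\bibitem{DL89b} R.J.~DiPerna, P.-L.~Lions, Global weak solutions of Vlasov--Maxwell
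systems. {\em Comm. Pure Appl. Math.} {\bf 42} (1989), 729--757.

\bibitem{DGO22} H.~Dong, Y.~Guo, Z.~Ouyang, The Vlasov--Poisson--Landau system with
the specular-reflection boundary condition. {\em Arch. Ration. Mech. Anal.}
{\bf 246} (2022), 333--396.

\bibitem{DY10} R.~Duan, T.~Yang, Stability of the one-species
Vlasov--Poisson--Boltzmann system. {\em SIAM J. Math. Anal.} {\bf 41} (2010),
2353--2387.

\bibitem{EGM10} R.~Esposito, Y.~Guo, R.~Marra, Phase transition in a
Vlasov--Boltzmann binary mixture. {\em Comm. Math. Phys.} {\bf 296} (2010), 1--33.

\bibitem{GPS88} F.~Golse, B.~Perthame, C.~Sulem, On a boundary layer problem for the
nonlinear Boltzmann equation. {\em Arch. Ration. Mech. Anal.} {\bf 103} (1988),
81--96.

\bibitem{Gu02} Y.~Guo, The Vlasov--Poisson--Boltzmann system near Maxwellians.
{\em Comm. Pure Appl. Math.} {\bf 55} (2002), 1104--1135.

\bibitem{Gu10} Y.~Guo, Decay and continuity of the Boltzmann equation in bounded
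domains. {\em Arch. Ration. Mech. Anal.} {\bf 197} (2010), 713--809.

\bibitem{HS78} I.~Hachisu, D.~Sugimoto, Gravothermal catastrophe and negative
specific heat of self-gravitating systems. {\em Progr. Theoret. Phys.} {\bf 60}
(1978), 123--135.

\bibitem{IK80} J.R.~Ipser, H.E.~Kandrup, On using entropy arguments to study the
evolution and secular stability of spherical stellar-dynamical systems II.
{\em Astrophys. J.} {\bf 241} (1980), 1141--1147.

\bibitem{Ka78} J.~Katz, On the number of unstable modes of an equilibrium.
{\em Mon. Not. R. Astron. Soc.} {\bf 183} (1978), 765--770.

\bibitem{Ki14} C.~Kim, Boltzmann equation with a large potential in a periodic box.
{\em Comm. Partial Differential Equations} {\bf 39} (2014), 1393--1423.

\bibitem{KL18} C.~Kim, D.~Lee, The Boltzmann equation with specular boundary
condition in convex domains. {\em Comm. Pure Appl. Math.} {\bf 71} (2018), 411--504.

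\bibitem{LY04} T.-P.~Liu, S.-H.~Yu, The Green's function and large-time behavior of
solutions for the one-dimensional Boltzmann equation. {\em Comm. Pure Appl. Math.}
{\bf 57} (2004), 1543--1608.

\bibitem{LW68} D.~Lynden-Bell, R.~Wood, The gravo-thermal catastrophe in isothermal
spheres and the onset of red-giant structure for stellar systems. {\em Mon. Not. R.
Astron. Soc.} {\bf 138} (1968), 495--525.

\bibitem{Mi00} S.~Mischler, On the trace problem for solutions of the Vlasov
equation. {\em Comm. Partial Differential Equations} {\bf 25} (2000), 1415--1443.

\bibitem{Ne66} J.~Ne\v cas, Sur les normes \'equivalentes dans $W^{(k)}_p(\Omega)$
et sur la coercivit\'e des formes formellement positives. In: {\em \'Equations aux
D\'eriv\'ees Partielles}, Presses de l'Universit\'e de Montr\'eal, 1966, 102--128.

\bibitem{Pa89} T.~Padmanabhan, Antonov instability and gravothermal catastrophe,
revisited. {\em Astrophys. J. Suppl.} {\bf 71} (1989), 651--664.

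\bibitem{PSZ} J.~Pr\"uss, G.~Simonett, R.~Zacher, Qualitative behavior of solutions
for thermodynamically consistent Stefan problems with surface tension. {\em Arch.
Ration. Mech. Anal.} {\bf 207} (2013), 611--667.

\bibitem{SB13} M.C.~Sormani, G.~Bertin, Gravothermal catastrophe: the dynamical
stability of a fluid model. {\em Astron. Astrophys.} {\bf 552} (2013), A37.
arXiv:1301.6038.

\bibitem{Vi70} I.~Vidav, Spectra of perturbed semigroups with applications to
transport theory. {\em J. Math. Anal. Appl.} {\bf 30} (1970), 264--279.

\end{thebibliography}
\end{document}
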